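\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\F}{\mathsf F}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\br}{\mathbf r}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\hm}{\widehat\mu}
\DeclareMathOperator{\re}{Re}
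\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{The finite-dimensional distributions of the Airy sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82B23, 82C22}

\begin{abstract}
We find an explicit formula for the joint law of the Airy sheet at any finite set of points. On a rectangular grid, the distribution function restricted to the cone of the quadrangle inequality is a convergent series of contour integrals, and derivatives of this series are the densities of the law on the faces of the cone. In particular, the two-point distribution function is a double integral of a Fredholm determinant.
\end{abstract}
\maketitle

\section{Introduction}

Planar growth models in the class of Kardar, Parisi and Zhang \cite{KPZ} are expected to share one scaling limit. This limit, the directed landscape, was constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}. It is assembled from independent copies of a random continuous function $\cS:\R^2\to\R$, the Airy sheet, which plays the part that the normal distribution plays for Brownian motion. The sheet gives the KPZ fixed point at time one from all initial conditions simultaneously:
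\[
h(y)=\sup_{x\in\R}\big(h_0(x)+\cS(x,y)\big).
\]

One profile $h$ at a time is well understood. Matetski, Quastel and Remenik \cite{MQR} expressed its law through Fredholm determinants, and Sarkar and Vir\'ag \cite{SV} proved that its increments on a compact interval are absolutely continuous with respect to Brownian motion. The law of the sheet is less accessible. It is defined by a limiting last passage problem, and to our knowledge no formula has been available even for the pair $(\cS(0,0),\cS(1,1))$. In this paper we compute all of its finite-dimensional distributions.

Every finite subset of the plane lies in a grid, so fix $p,q\ge1$ and points
\[
x_0>x_1>\dots>x_p,\qquad y_0<y_1<\dots<y_q,
\]
and put $S_{ij}=\cS(x_i,y_j)$. The pairs $(i,j)$ are called \textbf{nodes}. A node is \textbf{interior} if $i,j\ge1$, and is an \textbf{axis} node if exactly one of $i,j$ is zero. For an array $a=(a_{ij})$ write
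\[
\nabla a_{ij}=a_{ij}-a_{i-1,j}-a_{i,j-1}+a_{i-1,j-1},
\]
where entries with a negative index are zero. The quadrangle inequality says that $S$ takes values in the cone
\[
\cQ=\{a\text{ real}:\ \nabla a_{ij}\le0\text{ at every interior node}\}.
\]

For $\bz,\bw\in\C^n$ and a function $\phi$ of one variable, let
\[
\Lambda(\bz,\bw)=\prod_{k,l=1}^n(z_k-w_l),\qquad
d\mu(\bz)=\frac1{n!}\prod_{k\ne l}(z_k-z_l)\prod_{k=1}^n\frac{dz_k}{2\pi\ii},\qquad
\phi[\bz]=\sum_{k=1}^n\phi(z_k).
\]
The grid and the array $a$ enter our formula through the polynomials
\[
\phi_{ij}(z)=(y_j-x_i)z^2-a_{ij}z .
\]

\begin{definition}\label{d:chi}
Let $\bu,\bv\in\C^n$ with $u_k\ne v_l$ for all $k,l$. Put $\bz^{00}=\bv$ and attach $n$ integration variables $\bz^{ij}$ to every other node. Set $\chi_0=1$ and
\begin{equation}\label{e:chi}
\chi_n(\bu,\bv)=e^{\phi_{00}[\bv]-\phi_{pq}[\bu]}\int\frac{\Lambda(\bu,\bv)}{\Lambda(\bu,\bz^{pq})}
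\prod_{(i,j)\ne(0,0)}\frac{\Lambda(\bz^{ij},\bz^{i-1,j-1})\,e^{\nabla\phi_{ij}[\bz^{ij}]}}{\Lambda(\bz^{ij},\bz^{i-1,j})\,\Lambda(\bz^{ij},\bz^{i,j-1})}\,d\mu(\bz^{ij}),
\end{equation}
where a factor $\Lambda$ containing a negative index equals $1$.

The contours are as follows. Let $U_0$ be the union of $\{v_1,\dots,v_n\}$ and a half-plane $\{\re z\le b\}$ containing no $u_k$. Take $0<\eta<\operatorname{dist}(\{u_k\},U_0)/(2p+2q+2)$, and let $\partial_kU$ be the positively oriented boundary of the $k\eta$-neighbourhood of a set $U$. The interior variables $\bz^{ij}$ are integrated first, over $\partial_{i+j}U$, where $U$ is the finite set of values of the axis variables. The axis variables $\bz^{ij}$ are then integrated over $\partial_{i+j}U_0$.
\end{definition}

The interior integrals are finite sums of residues, and the axis integrals have Gaussian decay. By Cauchy's theorem the value does not depend on $b$ or $\eta$. We will see that $\chi_n$ extends to an entire function.

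Let $\gamma_+$ be the upward contour formed by the rays $\{re^{\pm\pi\ii/3}:r\ge1\}$ and the segment joining their endpoints. Let $\gamma_-$ be its mirror image in the imaginary axis, also oriented upward. Define
\begin{equation}\label{e:F}
\F(a)=\sum_{n=0}^\infty\frac{(-1)^n}{(n!)^2}\int_{\gamma_-^n}\int_{\gamma_+^n}
\det\Big[\frac1{u_k-v_l}\Big]^2\chi_n(\bu,\bv)\prod_{k=1}^ne^{(v_k^3-u_k^3)/3}\,\frac{dv_k}{2\pi\ii}\frac{du_k}{2\pi\ii}.
\end{equation}
Here is our main result.

\begin{theorem}\label{t:main}
The series \eqref{e:F} converges absolutely and defines an entire function of $a$. For every $a\in\cQ$,
\[
\PP\big(\cS(x_i,y_j)\le a_{ij}\text{ for all }i,j\big)=\F(a).
\]
\end{theorem}

These probabilities give the whole law. For a set $Z$ of interior nodes, let $\cQ_Z$ be the face of $\cQ$ on which $\nabla a_{ij}$ vanishes at the nodes of $Z$ and at no other interior node. Let $I_Z$ consist of all nodes except the nodes $(i-1,j)$ with $(i,j)\in Z$. The entries indexed by $I_Z$ are linear coordinates on $\cQ_Z$. Write $\partial_{ij}=\partial/\partial a_{ij}$.

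\begin{theorem}\label{t:law}
The restriction of the law of $S$ to $\cQ_Z$ is
\[
\Big(\prod_{(i,j)\in I_Z}\partial_{ij}\Big)\F(a)\prod_{(i,j)\in I_Z}da_{ij}.
\]
\end{theorem}

\begin{remark}
The faces partition $\cQ$, so Theorem \ref{t:law} is the Lebesgue decomposition of the law of $S$. The face $Z=\emptyset$ carries the absolutely continuous part. The other faces carry the singular part, which comes from the coalescence of geodesics. All the densities are real analytic.
\end{remark}

For two points the answer is simpler. Two points $(x,y),(x',y')$ with $x\le x'$ and $y\ge y'$ reduce to the Airy$_2$ process by shift invariance \cite{BGW,D}, so take $x<x'$ and $y<y'$. For $w\in\ii\R$, $\tau>0$ and $b\in\R$, let $g(s)=(w-s)e^{\tau s^2-bs}$ and
\[
H_{\tau,b}(u,v)=\frac{g(u)+g(v)}{u-v}+\int_{\ii\R}\frac{g(s)}{(u-s)(s-v)}\frac{ds}{2\pi\ii}.
\]
Given $\alpha,\beta,c\in\R$, let $D(c,w)$ be the Fredholm determinant $\det(I-K)$ on $(\gamma_+,dv/2\pi\ii)$ of the kernel
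\[
K(v,v')=\int_{\gamma_-}\frac{e^{v^3/3+(y-x')v^2-cv}}{e^{u^3/3+(y'-x)u^2-(\alpha+\beta-c)u}}\,
\frac{H_{x'-x,\alpha-c}(u,v)\,H_{y'-y,\beta-c}(u,v')}{(w-u)(w-v)}\frac{du}{2\pi\ii}.
\]
Let $D(c,\infty)$ be its limit as $w\to\ii\infty$.

\begin{theorem}\label{t:two}
For $x<x'$, $y<y'$ and $\alpha,\beta\in\R$,
\[
\PP\big(\cS(x,y)\le\alpha,\ \cS(x',y')\le\beta\big)
=\int_\R\bigg(\lim_{R\to\infty}\int_{-\ii R}^{\ii R}\big(D(c,w)-D(c,\infty)\big)\frac{dw}{2\pi\ii}\bigg)dc .
\]
\end{theorem}

\subsection{A short review of related work}
The Airy sheet was proposed by Corwin, Quastel and Remenik \cite{CQR}. The known formulas cover special families of constraints. A single row of $S$ is a sample of the parabolic Airy$_2$ process of Pr\"ahofer and Spohn \cite{PS}. Shift invariance, due to Borodin, Gorin and Wheeler \cite{BGW} and Dauvergne \cite{D}, extends this to endpoint pairs whose geodesics are forced to cross. The KPZ fixed point formula \cite{MQR}, together with the variational representation \cite{NQR}, gives $\PP(S\le a)$ when $a_{ij}=b_j-c_i$. These arrays form the smallest face of $\cQ$, which has dimension $p+q+1$, while $\cQ$ has dimension $(p+1)(q+1)$. The multi-time formulas of Johansson and Rahman \cite{JR} and of Liu \cite{Liu} also concern one initial condition. For coloured vertex models, Bufetov and Korotkikh \cite{BK} expressed $q$-moments of heights in general position by means of Hecke operators.

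There are structural results as well. Dauvergne and Zhang \cite{DZ} characterized the directed landscape by its KPZ fixed point marginals and independent increments. Tassopoulos and Sarkar \cite{TS} strengthened the theorem of \cite{SV} to mutual absolute continuity. Basu, Ganguly and Hammond \cite{BGH} showed that the difference of two rows of the sheet grows only on a set of dimension $1/2$. Last passage isometries for the sheet are studied by Dauvergne and Syed \cite{DS}.

\subsection{Plan of the paper}
Section \ref{s:pre} collects the results that we use. Section \ref{s:sort} proves an exact formula for Bernoulli last passage percolation. Section \ref{s:brown} transfers it to Brownian last passage percolation and estimates $\chi_n$. Theorem \ref{t:main} is proved in Section \ref{s:main}, and Theorems \ref{t:law} and \ref{t:two} in Section \ref{s:last}.

\subsection{Some comments on the proofs}
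As in \cite{SV}, we reduce a question about the sheet to last passage across finitely many Brownian lines. Here the reduction is algebraic: the $n$th term of \eqref{e:F} is determined by the problem with $n$ lines.

In the Bernoulli model we encode an array of constraints by a word. If the word is increasing, the constraints are nested and their probability comes from a Schur process. A divided difference in two column parameters sorts two adjacent letters. We reach a general array by a sequence of sorting moves, each of which adds one node to the integral \eqref{e:chi}. The sorting rule is a last passage version of the recursion of Lascoux and Sch\"utzenberger \cite{LS} for Grothendieck polynomials; compare Knutson and Miller \cite{KM}. The grid of variables was suggested by iterated residue formulas for degeneracy loci, as in \cite{R}. The passage to a series follows the pattern of Borodin and Okounkov \cite{BO} and Liu \cite{Liu}.

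We have no determinant for $\chi_n$, so Hadamard's inequality is not available to prove convergence. Instead we use the probabilistic meaning of $\chi_n$ to bound it on a real cone, and spread this bound to complex arguments by the two-constants theorem.

\section{Preliminaries}\label{s:pre}

\subsection{Brownian last passage percolation}
Let $B_1,\dots,B_N$ be independent two-sided Brownian motions with diffusion parameter $2$. For $x<y$ put
\[
B[x\to y]=\max_{x=t_0\le\dots\le t_N=y}\ \sum_{k=1}^N\big(B_k(t_k)-B_k(t_{k-1})\big).
\]
The following is \cite[Theorem 1.3]{DOV} after Brownian scaling.

\begin{theorem}\label{t:dov}
Let $\nu=N^{1/3}$. As $N\to\infty$, the function
\[
\cS_N(x,y)=B[x\to\nu/2+y]-2\nu^2-2\nu(y-x)
\]
converges in law to $\cS$, uniformly on compact sets.
\end{theorem}

The variables $B[x\to y]$ and $\cS(x,y)$ have no atoms, since they are affine images of the top GUE eigenvalue and of a Tracy--Widom variable. Exchanging the tails of two crossing paths gives the quadrangle inequality for $\cS_N$, and hence $S\in\cQ$.

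\subsection{Words and symmetric polynomials}\label{ss:words}
Consider words in the letters $1,\dots,n$, and let $L(w)$ be the length of the longest weakly increasing subsequence of $w$. A \textbf{column} is a strictly decreasing word, possibly empty. To the Schur polynomial $s_\lambda$ associate the formal sum of the reading words of all semistandard tableaux of shape $\lambda$. Extend this linearly to symmetric polynomials $f$ in $n$ variables. We use these facts from \cite[Chapters 2, 3 and 5]{Ful}.
\begin{itemize}
\item Knuth equivalence respects concatenation and preserves $L$ and the multiset of letters. On a reading word of shape $\lambda$ we have $L=\lambda_1$.
\item Modulo Knuth equivalence, the map from $f$ to its sum of words is a ring homomorphism. Substituting $u_k$ for the letter $k$ recovers $f(\bu)$.
\item The polynomial $\prod_k(1+\beta u_k)$ corresponds to the sum of all columns $\omega$ with weights $\beta^{|\omega|}$.
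\end{itemize}
Thus discarding the words with $L>a$ corresponds to the linear map $\Pi_a$ that keeps $s_\lambda$ if $\lambda_1\le a$ and kills it otherwise.

Write $\bz^a=\prod_kz_k^a$ and
\[
\hL(\bz,\bw)=\prod_{k,l}\Big(1-\frac{w_l}{z_k}\Big),\qquad
d\hm(\bz)=\frac1{n!}\prod_{k\ne l}\Big(1-\frac{z_l}{z_k}\Big)\prod_k\frac{dz_k}{2\pi\ii z_k}.
\]
The $s_\lambda$, indexed by weakly decreasing $\lambda\in\mathbb Z^n$, are an orthonormal basis of the symmetric functions in $L^2(\hm)$ on the unit torus. The Cauchy identity reads
\begin{equation}\label{e:cauchy}
\sum_{\lambda_1\le a}s_\lambda(\bu)s_\lambda(1/\bz)=\frac{\bu^a\bz^{-a}}{\hL(\bu,\bz)},\qquad \max_l|z_l|<\min_k|u_k|.
\end{equation}
Hence, on small circles,
\begin{equation}\label{e:Pi}
\Pi_af(\bu)=\oint\frac{\bu^a\bz^{-a}}{\hL(\bu,\bz)}f(\bz)\,d\hm(\bz).
\end{equation}

\subsection{Cauchy determinants and a maximum principle}
Put $V(\bz,\bw)=\prod_{k<l}(z_k-z_l)(w_l-w_k)$. Then
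\[
\mathsf C(\bz,\bw):=\det[(z_k-w_l)^{-1}]=V(\bz,\bw)/\Lambda(\bz,\bw).
\]
With $\bs^0=\bv$ and $\bs^{p+1}=\bu$ it follows that
\begin{equation}\label{e:chain}
\frac{\prod_{i=1}^pd\mu(\bs^i)}{\prod_{i=0}^p\Lambda(\bs^{i+1},\bs^i)}
=\frac1{V(\bu,\bv)}\prod_{i=0}^p\mathsf C(\bs^{i+1},\bs^i)\prod_{i=1}^p\frac{d\bs^i}{n!\,(2\pi\ii)^n}.
\end{equation}
There is an analogous identity for $\hL$, $\hm$ and $\det[(1-w_l/z_k)^{-1}]$.

Call a point of $\C^m$ \textbf{separated} if its coordinates are at mutual distance at least $m^{-3}$.

\begin{lemma}\label{l:sep}
If $f$ is holomorphic near the closed unit polydisc centred at $\bw\in\C^m$, then $|f(\bw)|$ is at most the maximum of $|f|$ over the separated points of this polydisc.
\end{lemma}

\begin{proof}
Let $w_k(\zeta)=w_k+k\zeta/m$. Then $w_k(\zeta)-w_l(\zeta)=(k-l)(\zeta-\zeta_{kl})/m$ for some $\zeta_{kl}\in\C$. Some $\rho\in(0,1]$ is at distance at least $m^{-2}$ from all $\binom m2$ numbers $|\zeta_{kl}|$. Apply the maximum principle on $|\zeta|\le\rho$.
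\end{proof}

\section{Sorting constraints in Bernoulli last passage percolation}\label{s:sort}

Fix $n$, a symmetric polynomial $f$, and a positive integer $m_{ij}$ for each axis node. Let $M=m_{01}+\dots+m_{0q}$. We consider weighted words
\[
w^p\cdots w^1\,w^0\,\omega_1\cdots\omega_M .
\]
The word $w^0$ ranges over the sum of words associated to $f$. For $i\ge1$, the word $w^i$ is a concatenation of $m_{i0}$ columns, each with parameter $1$. Each $\omega_c$ is a column with parameter $\beta_c$. A column $\omega$ with parameter $\beta$ has weight $\beta^{|\omega|}$, and each letter $k$ has weight $u_k$. Write $W(\cE)$ for the total weight of a set $\cE$ of configurations. Let
\[
L_i(y)=L(w^i\cdots w^0\omega_1\cdots\omega_y),\qquad L_{ij}=L_i(m_{01}+\dots+m_{0j}).
\]
Note that $L_i(y)-L_i(y-1)\in\{0,1\}$.

For a set $D$ of columns let $\psi_D(\bz)=\prod_{c\in D}\prod_k(1+\beta_cz_k)$. Let $\psi_{i0}$ be this product for the columns of $w^i$, and $\psi_{0j}$ the product for the $j$th block of $m_{0j}$ columns $\omega_c$. Put $\psi_{ij}=1$ at interior nodes, and let $\Psi$ be the product of the $\psi_{ij}$ over all axis nodes.

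An integer array $A$ is \textbf{admissible} if the increments $d_{ij}=A_{ij}-A_{i,j-1}$ satisfy
\[
m_{0j}\ge d_{0j}\ge d_{1j}\ge\dots\ge d_{pj}\ge0,\qquad 1\le j\le q.
\]
For such $A$, with $\bz^{00}=\bv$, define
\begin{equation}\label{e:X}
X_n(\bu,\bv)=\frac{\bu^{A_{pq}}}{\bv^{A_{00}}}\oint\frac{\hL(\bu,\bv)}{\hL(\bu,\bz^{pq})}
\prod_{(i,j)\ne(0,0)}\frac{\hL(\bz^{ij},\bz^{i-1,j-1})\,\psi_{ij}(\bz^{ij})\,(\bz^{ij})^{-\nabla A_{ij}}}{\hL(\bz^{ij},\bz^{i-1,j})\,\hL(\bz^{ij},\bz^{i,j-1})}\,d\hm(\bz^{ij}).
\end{equation}
The contours are circles about $0$ that enclose $\bv$ but not $\bu$, with radii strictly increasing in $i$ and in $j$. Set $X_0=1$.

\begin{theorem}\label{t:disc}
Let $A$ be admissible.
\begin{enumerate}
\item[(i)] On small circles,
\[
W(L_{ij}\le A_{ij}\text{ for all }i,j)=\oint f(\bv)\frac{X_n(\bu,\bv)}{\hL(\bu,\bv)}\,d\hm(\bv).
\]
\item[(ii)] $X_n$ is a Laurent polynomial, symmetric in $\bu$ and in $\bv$. At $u_n=v_n=z$ it equals $\Psi(z)X_{n-1}$.
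\item[(iii)] If all $\beta_c=1$ and $u_k>v_l>0$ for all $k,l$, then $0\le X_n(\bu,\bv)\le\Psi(\bu)\bu^{A_{00}}\bv^{-A_{00}}$.
\end{enumerate}
\end{theorem}

We need two lemmas. For a sequence of \textbf{labels} $\ell\in\{-1,0,\dots,p\}^M$, let $\cE(\ell)$ be the set of configurations with
\[
L_i(y)\le b_i(y):=A_{i0}+\#\{c\le y:\ell_c\ge i\}\qquad\text{for all }0\le i\le p,\ 0\le y\le M.
\]
For $1\le y<M$ define an operator on polynomials in $\beta_1,\dots,\beta_M$ by
\[
\pi_yG=\frac{\beta_{y+1}G(\dots,\beta_y,\beta_{y+1},\dots)-\beta_yG(\dots,\beta_{y+1},\beta_y,\dots)}{\beta_{y+1}-\beta_y}.
\]

\begin{lemma}\label{l:sort}
We have $\pi_yW(\cE(\ell))=W(\cE(\ell'))$, where $\ell'$ is obtained from $\ell$ by putting $\ell_y,\ell_{y+1}$ in decreasing order.
\end{lemma}

\begin{proof}
The bounds for $\ell$ and $\ell'$ differ only at position $y$, where the bound for $\ell'$ is $\min(b_i(y-1)+1,b_i(y+1))$. This bound follows from those at $y\pm1$. So $\cE(\ell')$ is $\cE(\ell)$ with the constraints at $y$ removed.

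Fix everything except $\omega_y$ and $\omega_{y+1}$. Go through the letters in increasing order. Write an opening bracket for each letter lying only in $\omega_y$ and a closing bracket for each letter lying only in $\omega_{y+1}$, and match the brackets in the usual way. If $m$ letters are unmatched, then for some $k$ the largest $k$ of them lie in $\omega_y$ and the others in $\omega_{y+1}$. Letting $k$ range over $0,\dots,m$ does not change the matching. It partitions the pairs of columns into strings. Along a string the weights are $\kappa\beta_y^k\beta_{y+1}^{m-k}$, with $\kappa$ symmetric in $\beta_y,\beta_{y+1}$.

Restrict $\omega_y\omega_{y+1}$ to an interval of letters. The result has $L\ge1$ if the interval meets one of the columns. It has $L=2$ exactly when the interval contains a common letter or a matched pair. Neither condition depends on $k$. Hence $L_i(y')$ is constant along a string for all $y'\ne y$, and $\cE(\ell')$ is a union of strings.

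Take a string in $\cE(\ell')$. The value $L_i(y)$ depends on $\omega_y$ only through its largest letter, which is the same for all $k\ge1$. For $k=0$, every letter of $\omega_y$ is at most some letter of $\omega_{y+1}$. A subsequence ending in $\omega_y$ can then be extended, so
\[
L_i(y)\le\max\big(L_i(y-1),L_i(y+1)-1\big)\le b_i(y).
\]
Thus $\cE(\ell)$ contains either the whole string or only its member $k=0$. The operator $\pi_y$ maps both $\kappa\beta_{y+1}^m$ and $\kappa\sum_k\beta_y^k\beta_{y+1}^{m-k}$ to the latter. Summing over strings proves the lemma.
\end{proof}

For an interval $D$ of positions, let $\pi_D$ be the composition of the operators $\pi_y$ in a fixed bubble sort of $D$. By Lemma \ref{l:sort}, applying $\pi_D$ to $W(\cE(\ell))$ puts the labels in $D$ in decreasing order. The next lemma gives its effect on integrands.

\begin{lemma}\label{l:dual}
Split $D$ into an initial interval $P$ and a final interval $P'$, and let $d=|P'|$. For $|t_k|<|z_l|<|u_m|$,
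\begin{equation}\label{e:dual}
\pi_D\big[\psi_P(\bt)\psi_{P'}(\bu)\big]=\oint\frac{\hL(\bu,\bt)\,\psi_D(\bz)\,\bu^d\bz^{-d}}{\hL(\bu,\bz)\,\hL(\bz,\bt)}\,d\hm(\bz).
\end{equation}
\end{lemma}

\begin{proof}
Use the model with only the word $w^0$ and the columns in $D$, so that $p=0$, and with $A_{00}=a$. Give $P$ the label $-1$ and $P'$ the label $0$. The constraints amount to $L_0(|P|)\le a$. After sorting, they amount to $L_0(0)\le a$ and $L_0(|D|)\le a+d$. Therefore
\[
\pi_D\big[\psi_{P'}\Pi_a(\psi_Pf)\big]=\Pi_{a+d}(\psi_D\Pi_af).
\]
By \eqref{e:Pi}, the two sides of \eqref{e:dual}, divided by $\hL(\bu,\bt)$, have the same integral against $f(\bt)\bt^{-a}d\hm(\bt)$. The functions $f(\bt)\bt^{-a}$ span all symmetric Laurent polynomials, so the two sides agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:disc}]
We proceed in four steps.

\medskip\noindent\textbf{Step 1.} Put $d_{-1,j}=m_{0j}$. Let $\ell^*$ be the label sequence that is decreasing on each block and has exactly $d_{ij}$ labels $\ge i$ in block $j$. Since the increments of $L_i$ are $0$ or $1$, the set in (i) is $\cE(\ell^*)$.

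Let $\ell^\circ$ be the increasing rearrangement of $\ell^*$, and let $C_i$ be the interval on which it equals $i$. For $\ell^\circ$, the bound $b_i$ equals $A_{i0}$ up to the end of $C_{i-1}$ and then rises at every step. So only the constraint at the end of $C_{i-1}$ matters. These $p+1$ constraints concern nested subwords, and Section \ref{ss:words} gives
\[
W(\cE(\ell^\circ))=\psi_{C_p}\,\Pi_{A_{p0}}\psi_{p0}\psi_{C_{p-1}}\cdots\Pi_{A_{10}}\psi_{10}\psi_{C_0}\,\Pi_{A_{00}}\psi_{C_{-1}}f,
\]
with each operator acting on everything to its right. By \eqref{e:Pi}, this is the integral in (i) with $X_n$ replaced by
\[
X_n^\circ=\psi_{C_p}(\bu)\psi_{C_{-1}}(\bv)\frac{\bu^{A_{p0}}}{\bv^{A_{00}}}\oint\frac{\hL(\bu,\bv)}{\hL(\bu,\bz^{p0})}
\prod_{i=1}^p\frac{(\psi_{i0}\psi_{C_{i-1}})(\bz^{i0})\,(\bz^{i0})^{-\nabla A_{i0}}}{\hL(\bz^{i0},\bz^{i-1,0})}\,d\hm(\bz^{i0}).
\]

\medskip\noindent\textbf{Step 2.} We transform $\ell^\circ$ into $\ell^*$. Write $\bz^{p+1,j}=\bu$, and cut $C_p$ into $q$ consecutive runs of lengths $d_{p1},\dots,d_{pq}$. For $i=p,p-1,\dots,0$, and for $j=1,\dots,q$ within each $i$, we make one move. Before move $(i,j)$ the situation is as follows.
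\begin{itemize}
\item The $j$th run $P'$ has $d_{ij}$ positions, with labels $\ge i$ in decreasing order. Its parameters enter the integrand only through $\psi_{P'}(\bz^{i+1,j})$.
\item Immediately to its left is an interval $P$ holding the labels $i-1$ not yet placed in the first $j-1$ runs. Its parameters enter only through $\psi_P(\bz^{i,j-1})$.
\end{itemize}
For $j=1$ we have $P=C_{i-1}$. The move applies $\pi_D$ with $D=P\cup P'$. This sends the labels $i-1$ to the right end of $D$. By Lemma \ref{l:dual}, it also replaces $\psi_P(\bz^{i,j-1})\psi_{P'}(\bz^{i+1,j})$ by an integral over new variables $\bz^{ij}$ of
\[
\frac{\hL(\bz^{i+1,j},\bz^{i,j-1})}{\hL(\bz^{i+1,j},\bz^{ij})\,\hL(\bz^{ij},\bz^{i,j-1})}\,\psi_D(\bz^{ij})\,(\bz^{i+1,j})^{d_{ij}}(\bz^{ij})^{-d_{ij}}\,d\hm(\bz^{ij}).
\]
The first $d_{i-1,j}$ positions of $D$ become the new $j$th run, and the rest become the next $P$. This restores the situation above, and $P$ is empty after $j=q$.

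After the last move the labels are $\ell^*$, and block $j$ enters through $\psi_{0j}(\bz^{0j})$. The factors $\hL(\bu,\bz^{pj})$ telescope to $1/\hL(\bu,\bz^{pq})$. The exponent of $\bu$ is $A_{p0}+\sum_jd_{pj}=A_{pq}$. For $j\ge1$, the exponent of $\bz^{ij}$ is $d_{i-1,j}-d_{ij}$ if $i\ge1$ and $-d_{0j}$ if $i=0$; in both cases this is $-\nabla A_{ij}$. So the moves take $X_n^\circ$ to $X_n$, and (i) follows from Lemma \ref{l:sort}.

\medskip\noindent\textbf{Step 3.} The analogue of \eqref{e:chain} and the Cauchy--Binet formula give
\[
X_n^\circ(\bu,\bv)=\det\Big[\frac{X_1^\circ(u_k,v_l)}{1-v_l/u_k}\Big]\Big/\det\Big[\frac1{1-v_l/u_k}\Big].
\]
The function $X_1^\circ(u,v)/(1-v/u)$ is obtained from $\psi_{C_{-1}}(v)\sum_{m\le A_{00}}(u/v)^m$ by multiplying by polynomials in $u$ and truncating high powers of $u$. Its coefficient of $u^m$ is therefore zero for large $m$, and is $\Psi(v)v^{-m}$ for all sufficiently negative $m$. So $X_1^\circ$ is a Laurent polynomial with $X_1^\circ(z,z)=\Psi(z)$.

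After multiplication by $\hL(\bu,\bv)$, the numerator above is a Laurent polynomial antisymmetric in $\bu$ and in $\bv$. It is divisible by both Vandermonde determinants, so $X_n^\circ$ is a symmetric Laurent polynomial. Comparing the poles of the two determinants at $u_n=v_n=z$ gives $X_n^\circ=\Psi(z)X_{n-1}^\circ$ there. The moves do not depend on $n$. They commute with multiplication by $\Psi(z)$, which is symmetric in the $\beta_c$. This proves (ii).

\medskip\noindent\textbf{Step 4.} Let $c_\lambda=\oint s_\lambda(\bv)X_n(\bu,\bv)\hL(\bu,\bv)^{-1}d\hm(\bv)$. For a partition $\lambda$, part (i) with $f=s_\lambda$ identifies $c_\lambda$ as a total weight. Dropping every constraint except $L_{00}\le A_{00}$ gives
\[
0\le c_\lambda\le\mathbf 1\{\lambda_1\le A_{00}\}\,s_\lambda(\bu)\Psi(\bu).
\]
Adding an integer $h$ to all entries of $A$ multiplies $X_n$ by $\bu^h\bv^{-h}$, so the same inequalities hold for all weakly decreasing $\lambda\in\mathbb Z^n$. Now $X_n/\hL=\sum_\lambda c_\lambda s_\lambda(1/\bv)$ on a small torus. By comparison with \eqref{e:cauchy}, this identity extends to $0<|v_l|<\min_ku_k$. For positive $\bv$ all its terms are nonnegative, and \eqref{e:cauchy} gives (iii).
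\end{proof}

\section{The joint law of Brownian last passage values}\label{s:brown}

In this section and the next, $C$ and $c$ denote positive constants that do not depend on $n$ or $N$. We write $|\bz|^2=\sum_k|z_k|^2$.

\begin{proposition}\label{p:brown}
Let $a\in\cQ$. Then $\chi_n$ extends to an entire function of $(\bu,\bv)$, symmetric in $\bu$ and in $\bv$, with the following properties.
\begin{enumerate}
\item[(i)] At $u_n=v_n$ we have $\chi_n=\chi_{n-1}$.
\item[(ii)] If $\bu,\bv$ are real and $u_k>v_l$ for all $k,l$, then $0\le\chi_n(\bu,\bv)\le e^{\phi_{00}[\bv]-\phi_{00}[\bu]}$.
\item[(iii)] If $x_0<y_0$, then for $N$ Brownian lines,
\[
\PP\big(B[x_i\to y_j]\le a_{ij}\text{ for all }i,j\big)=\int_{(-1+\ii\R)^N}\frac{\chi_N(\mathbf 0,\bv)}{\Lambda(\mathbf 0,\bv)}\,d\mu(\bv).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Adding $T$ to all $y_j$ multiplies $\chi_n$ by $\exp(T\sum_k(v_k^2-u_k^2))$, so we may assume $x_0<y_0$ throughout. Let $\tau_{ij}$ be the coefficient of $z^2$ in $\nabla\phi_{ij}$. It is positive at $(0,0)$ and at axis nodes, and zero at interior nodes. For $\e>0$ set
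\[
m_{ij}=2\lfloor4\tau_{ij}\e^{-2}\rfloor,\qquad \nabla A_{ij}=m_{ij}/2+\lfloor\nabla a_{ij}/\e\rfloor .
\]
The array $A$ is admissible for small $\e$. Take all $\beta_c=1$ and $f(\bz)=\prod_k(1+z_k)^{m_{00}}$, and define
\[
\chi_n^\e(\bu,\bv)=\frac{f(e^{\e\bv})}{f(e^{\e\bu})\Psi(e^{\e\bu})}X_n(e^{\e\bu},e^{\e\bv}).
\]
We claim that $\chi_n^\e\to\chi_n$ locally uniformly on the set where $u_k\ne v_l$ for all $k,l$.

First we change the contours in \eqref{e:X}. Take the interior circles larger than the axis circles. As a function of one interior variable $z$ at node $(i,j)$, the integrand is $O(z^{-\nabla A_{ij}})$ at the origin, and $\nabla A_{ij}\le0$. So its only poles inside the circle are at $\bz^{i-1,j}$ and $\bz^{i,j-1}$. In order of increasing $i+j$, we can therefore contract the interior circles to nested loops around the axis variables. We then shrink the axis circles, leaving nested loops around $\bv$.

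Substitute $z=e^{\e\zeta}$. The contours become those of Definition \ref{d:chi}, drawn on the cylinder $\C/2\pi\ii\e^{-1}\mathbb Z$. The resulting integral is analytic on the connected set where $u_k\ne v_l$, so it represents $\chi_n^\e$ on all of that set.

Each factor $\hL$ or $d\hm$ is asymptotic to $\e^{n^2}$ times the corresponding $\Lambda$ or $d\mu$. The powers of $\e$ cancel, because $(p+1)(q+1)-1+pq=p(q+1)+q(p+1)$. The powers of $2$ cancel as well, and the weight at node $(i,j)$ becomes
\[
\cosh(\e\zeta/2)^{m_{ij}}e^{-\e\lfloor\nabla a_{ij}/\e\rfloor\zeta}\longrightarrow e^{\nabla\phi_{ij}(\zeta)}.
\]
For bounded $\re\zeta$ and $|\im\zeta|\le\pi/\e$, this weight is bounded. If $\tau_{ij}>0$, it is at most $Ce^{-c(\im\zeta)^2}$. For bounded $\re\zeta$, the quantity $\e^{-1}|1-e^{-\e\zeta}|$ is comparable to the distance from $\zeta$ to $0$ on the cylinder. So the denominators stay bounded below and the numerators grow polynomially. The interior contours have bounded length. Dominated convergence now proves the claim.

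By Theorem \ref{t:disc}(ii), $\chi_n^\e$ is holomorphic on any given compact set once $\e$ is small. Lemma \ref{l:sep}, applied to $\chi_n^\e-\chi_n^{\e'}$, upgrades the claim to uniform convergence on all compact sets. So $\chi_n$ is entire, and (i) and (ii) follow from parts (ii) and (iii) of Theorem \ref{t:disc}.

For (iii), take $n=N$ and all $u_k=1$ in Theorem \ref{t:disc}(i), and divide by the total weight. By Knuth equivalence we may regard $w^0$ as a concatenation of $m_{00}$ columns. Each letter then appears in each column independently with probability $1/2$, and $L_{ij}$ is a last passage value across $N$ independent Bernoulli walks. Subtract half the number of columns from $L_{ij}$ and multiply by $\e$. By Donsker's theorem the resulting array converges in law to $(B[x_i\to y_j])$. The integral converges by the same domination as above, with $\bv$ on the line $\re v=-1$ and $U_0=\{\re z\le-1\}$.
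\end{proof}

We next estimate $\chi_n$, first crudely. Let $\|a\|=\max|a_{ij}|$.

\begin{lemma}\label{l:crude}
The function $\chi_n$ is entire jointly in $(\bu,\bv,a)$, and
\[
\log|\chi_n(\bu,\bv)|\le C\big(n^2\log(n+1)+n\|a\|^2+|\bu|^2+|\bv|^2\big),
\]
where $C$ depends only on the grid.
\end{lemma}

\begin{proof}
Write $\bs^i=\bz^{i0}$ and $\bt^j=\bz^{0j}$. Let $J$ be the integral over the interior variables of $1/\Lambda(\bu,\bz^{pq})$ times the factors of \eqref{e:chi} indexed by interior nodes.

Suppose the axis variables are distinct, and evaluate $J$ by residues in order of increasing $i+j$. We claim that every nonzero term places $\bz^{ij}$ at $n$ distinct points, each of which is either an $\bs^i$-variable used at $(i,j-1)$ or a $\bt^j$-variable used at $(i-1,j)$. Indeed, by induction the other points used at these two nodes are also used at $(i-1,j-1)$. The numerator cancels their poles, and the remaining poles are simple. Distinctness is forced by $d\mu$.

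So $J$ is a sum of at most $C^n$ terms. Each is a product of at most $Cn^2$ differences of variables or their inverses, times an exponential in which every axis variable occurs a bounded number of times. The variables $\bu$ occur only in factors $(u_k-s_l^p)^{-1}$ and $(u_k-t_l^q)^{-1}$, each at most once. Hence
\[
E=\Lambda(\bu,\bs^p)\Lambda(\bu,\bt^q)J
\]
is holomorphic where the axis variables are distinct. By its definition as an integral, it is also holomorphic where no axis variable equals any $u_k$. The remaining set has codimension two, so $E$ is entire.

Let $\bw$ list the variables $\bu,\bv,\bs^i,\bt^j$. The residue formula and Lemma \ref{l:sep} give, for every $\delta>0$,
\begin{equation}\label{e:E}
|E|\le\big(Cn^3(2+|\bw|)\big)^{Cn^2}e^{C\|a\|\sum_k(1+|w_k|)}
\le e^{C_\delta(n^2\log(n+1)+n\|a\|^2)+\delta|\bw|^2}.
\end{equation}

Now apply \eqref{e:chain} to the $\bs$-variables and to the $\bt$-variables, and expand the Cauchy determinants. This writes $V(\bu,\bv)^2\chi_n/\Lambda(\bu,\bv)$ as a sum of at most $n!^{\,p+q+2}$ integrals of $E$ times the exponential weights. In each integral the denominator is a product of $2n$ chains, of the form
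\[
(u_k-s^p)(s^p-s^{p-1})\cdots(s^1-v_l)
\]
or its analogue in $t$. Every axis variable lies in one chain, and every $u_k$ and every $v_l$ lies in two.

Choose the half-plane in $U_0$ far to the left, so that each contour is a vertical line together with small circles around $\bv$. Evaluating the circles, we find that for some $0\le h\le p$ the variables $s^1,\dots,s^h$ of a chain equal $v_l$ and the others are on vertical lines. Since $E$ is entire, these lines may be moved to
\[
\re s^i=-|u_k|-|v_l|-p-1+i,
\]
separately for each chain. Every factor in the denominator then has modulus at least $1$, except for a factor $u_k-v_l$ when $h=p$. The same holds for the $t$-chains.

This representation shows that $V^2\Lambda\chi_n$ is entire in $(\bu,\bv,a)$. By Proposition \ref{p:brown} it is divisible by $V^2\Lambda$ for $a\in\cQ$. Divisibility means that certain derivatives vanish on certain hyperplanes. As $\cQ$ has nonempty interior among real arrays, it holds for all complex $a$. So $\chi_n$ is jointly entire.

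Finally, take $\delta$ in \eqref{e:E} less than half of every $\tau_{ij}$ at an axis node, and let $(\bu,\bv)$ be separated. The Gaussian integrals along each chain are at most
\[
Cn^3\exp\big(C(|u_k|^2+|v_l|^2+\|a\|^2)\big).
\]
Also $|V|^{-2}\le(2n)^{6n^2}$ and $|\Lambda|\le(2+|\bu|+|\bv|)^{n^2}$. This gives the bound at separated points, and Lemma \ref{l:sep} gives it everywhere.
\end{proof}

The term $n^2\log(n+1)$ is too large for summing \eqref{e:F}. We reduce it by using Proposition \ref{p:brown}(ii).

\begin{proposition}\label{p:fine}
Uniformly for $a$ in a bounded set of complex arrays,
\[
\log|\chi_n(\bu,\bv)|\le Cn^{49/25}+Cn^{1/5}\big(|\bu|^2+|\bv|^2\big).
\]
\end{proposition}

\begin{proof}
For $\zeta\in\C$ put
\begin{align*}
u_k(\zeta)&=\re u_k+\zeta\im u_k+(1+|u_k|)(1+\zeta^2),\\
v_k(\zeta)&=\re v_k+\zeta\im v_k-(1+|v_k|)(1+\zeta^2),\\
a_{ij}(\zeta)&=\re a_{ij}+\zeta\im a_{ij}-4\|a\|\,ij\,(1+\zeta^2).
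\end{align*}
Let $G(\zeta)$ be the value of $\chi_n$ at these arguments. Then $G$ is entire and $G(\ii)=\chi_n(\bu,\bv)$. For real $\zeta$ we have $u_k(\zeta)>0>v_l(\zeta)$ and $a(\zeta)\in\cQ$.

Let $\rho\ge2$ and $\Sigma=n+|\bu|^2+|\bv|^2$. On $[-\rho,\rho]$, Proposition \ref{p:brown}(ii) gives $\log|G|\le C\rho^4\Sigma$. On $|\zeta|=\rho$, Lemma \ref{l:crude} gives $\log|G|\le C\rho^4\Sigma+Cn^2\log(n+1)$. In the upper half-disc of radius $\rho$, the arc has harmonic measure $\frac4\pi\arctan(1/\rho)\le2/\rho$ as seen from $\ii$. Since $\log|G|$ is subharmonic,
\[
\log|G(\ii)|\le C\rho^4\Sigma+C\rho^{-1}n^2\log(n+1).
\]
Take $\rho=2n^{1/20}$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

We first write the distribution function of $\cS_N$ as a sum in which the functions $\chi_n$ do not depend on $N$. With $\nu=N^{1/3}$, let
\[
\theta(z)=\nu z^2/2-\nu^2z,\qquad f_\nu(z)=\nu^3\log(1+z/\nu)+\theta(z).
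\]
The function $e^{f_\nu}$ is entire because $\nu^3=N$. Let $\gamma_-^\nu$ be the positively oriented loop around $-\nu$ formed by $\gamma_-\cap\{|u|\le\nu\}$ and the arc $\{\nu(e^{\ii t}-1):\pi/3\le t\le5\pi/3\}$.

\begin{proposition}\label{p:series}
For $a\in\cQ$ and all large $N$,
\[
\PP\big(\cS_N(x_i,y_j)\le a_{ij}\text{ for all }i,j\big)
=\sum_{n=0}^N(-1)^n\int_{(\gamma_-^\nu)^n}\int_{\gamma_+^n}\frac{\chi_n(\bu,\bv)}{\Lambda(\bu,\bv)^2}\,e^{f_\nu[\bv]-f_\nu[\bu]}\,d\mu(\bv)\,d\mu(\bu).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{p:brown}(iii) to the points $x_i$ and $y_j+\nu/2$ and to the array $a_{ij}+2\nu^2+2\nu(y_j-x_i)$, which lies in $\cQ$. The new polynomial at node $(i,j)$, evaluated at $z+\nu$, is $\phi_{ij}(z)+\theta(z)$ plus a constant. The constants cancel in \eqref{e:chi}, because $\sum_{i,j}\nabla\phi_{ij}=\phi_{pq}$. So the probability is the value at $\br=(-\nu,\dots,-\nu)$ of
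\[
\int_{(-\nu-1+\ii\R)^N}\frac{\chi_N(\br,\bv)}{\Lambda(\br,\bv)}\,e^{\theta[\bv]-\theta[\br]}\,d\mu(\bv).
\]

Take the $r_k$ distinct and close to $-\nu$, and move the contours right to $\gamma_+$. By Lemma \ref{l:crude}, the factor $e^{\theta}$ ensures decay at infinity once $\nu$ is large. Suppose $n$ variables reach $\gamma_+$ and the others are caught at the poles $r_k$, $k\notin I$, where $|I|=n$. By Proposition \ref{p:brown}(i), $\chi_N$ reduces to $\chi_n(\br_I,\bv)$. With $R(z)=\prod_{k=1}^N(z-r_k)$, the contribution of $I$ is
\[
(-1)^n\int_{\gamma_+^n}\frac{\chi_n(\br_I,\bv)\,e^{\theta[\bv]-\theta[\br_I]}}{\Lambda(\br_I,\bv)^2}\,
\frac{\prod_lR(v_l)}{\prod_{l\in I,\,k\notin I}(r_l-r_k)}\,d\mu(\bv).
\]
For a symmetric function $G$ holomorphic inside $\gamma_-^\nu$,
\[
\sum_{|I|=n}\frac{G(\br_I)}{\prod_{l\in I,\,k\notin I}(r_l-r_k)}=\int_{(\gamma_-^\nu)^n}\frac{G(\bu)}{\prod_lR(u_l)}\,d\mu(\bu).
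\]
Sum over $I$ and let all $r_k\to-\nu$.
\end{proof}

Note that
\[
\frac{d\mu(\bv)\,d\mu(\bu)}{\Lambda(\bu,\bv)^2}=\frac{\mathsf C(\bu,\bv)^2}{(n!)^2}\prod_k\frac{dv_k}{2\pi\ii}\frac{du_k}{2\pi\ii}.
\]
The Cauchy determinant supplies the decay in $n$.

\begin{lemma}\label{l:gram}
If all $v_l\in\gamma_+$ and all $\re u_k\le-1/2$, then
\[
|\mathsf C(\bu,\bv)|^2e^{-|\bv|^2}\le Ce^{-cn^2/\log(n+1)}.
\]
\end{lemma}

\begin{proof}
We have $(v-u)^{-1}=\int_0^\infty e^{-tv}e^{tu}dt$. The Cauchy--Schwarz inequality for Gram determinants gives $|\mathsf C(\bu,\bv)|^2\le\Gamma(\bv)\Gamma(-\bu)$, where
\[
\Gamma(\bv)=\det\Big[\frac1{v_k+\bar v_l}\Big]=\prod_k\frac1{2\re v_k}\prod_{k<l}\Big|\frac{v_k-v_l}{v_k+\bar v_l}\Big|^2 .
\]
Every factor of $\Gamma(\bv)$ and of $\Gamma(-\bu)$ is at most $1$.

If at least half of the $v_k$ have modulus greater than $n$, then $|\bv|^2\ge n^3/2$ and we are done. Otherwise, use that $\re v\ge|v|/2$ on $\gamma_+$. We can cut $\gamma_+\cap\{|v|\le n\}$ into at most $C\log(n+1)$ pieces, within each of which $|v-v'|\le|v+\bar v'|/2$. For large $n$, at least $cn^2/\log(n+1)$ pairs $v_k,v_l$ share a piece. Each such pair contributes a factor at most $1/4$.
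\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $f_\nu(0)=0$ and $f_\nu'(z)=\nu z^2/(\nu+z)$, we have $f_\nu(z)\to z^3/3$ locally uniformly. We also have
\begin{align*}
\frac d{dr}\re f_\nu(re^{\pm\pi\ii/3})&\le-\frac{\nu r^2}{2(\nu+r)}&&(r\ge0),\\
\frac d{dr}\re f_\nu(re^{\pm2\pi\ii/3})&\ge\frac{r^2}2&&(0\le r\le\nu),\\
\re f_\nu(\nu(e^{\ii t}-1))&=\nu^3(1-\cos t)^2\ge\nu^3/4&&(\pi/3\le t\le5\pi/3).
\end{align*}
So $\re f_\nu$ on $\gamma_+$ and $-\re f_\nu$ on $\gamma_-^\nu$ are both at most $C-c|z|^2\min(|z|,\nu)$.

For $n\le\nu^3$ we have $n^{1/5}\le\nu^{3/5}$. Hence, for all large $\nu$,
\[
Cn^{1/5}|z|^2-c|z|^2\min(|z|,\nu)\le C'n^{3/5}-2|z|^2 .
\]
Combine this with Proposition \ref{p:fine} and Lemma \ref{l:gram}. The integrand of the $n$th term in Proposition \ref{p:series} is at most
\[
\exp\Big(Cn^{49/25}-\frac{cn^2}{\log(n+1)}\Big)\,e^{-|\bu|^2-|\bv|^2},
\]
uniformly in $N\ge n$ for $N$ large. The integral of the last factor is at most $C^n$, so the bounds are summable in $n$.

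The same estimate applies to the terms of \eqref{e:F}, uniformly for $a$ in bounded complex sets. So $\F$ is entire. By dominated convergence, the sum in Proposition \ref{p:series} tends to $\F(a)$. By Theorem \ref{t:dov} and the absence of atoms, the probability tends to $\PP(S\le a)$.
\end{proof}

\section{Densities and the two-point function}\label{s:last}

\begin{proof}[Proof of Theorem \ref{t:law}]
Call the entries indexed by $I_Z$ free. For $(i,j)\in Z$ and $a\in\cQ$ we have
\begin{equation}\label{e:lower}
a_{i-1,j}\ge a_{ij}+a_{i-1,j-1}-a_{i,j-1},
\end{equation}
with equality on $\cQ_Z$. The entries on the right have a smaller difference between their second and first index. So on $\cQ_Z$, induction on this difference expresses all entries linearly through the free ones.

Let $U$ be a half-open cube in the free coordinates whose closure lies in $\cQ_Z$. Cut it into cubes $U'$ of side $h$, and let $b\in\cQ_Z$ be the upper corner of $U'$. Define an array $\xi$ by $\xi_{ij}=0$ at free entries and $\xi_{ij}=3^{j-i}$ at the others. Then $\nabla\xi_{ij}\le-3^{j-i}$ for $(i,j)\in Z$.

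Put $b'=b+\kappa h\xi$, where $\kappa$ is a large constant. For small $h$, every array obtained from $b'$ by lowering some free entries by $h$ lies in $\cQ$. By Theorem \ref{t:main}, the alternating sum of $\F$ over these arrays is the probability of
\[
E_{U'}=\{\text{the free entries of $S$ lie in $U'$, and }S_{ij}\le b_{ij}'\text{ at the other nodes}\}.
\]
Since $\F$ is smooth, the sum of these probabilities over $U'$ converges as $h\to0$ to $\int_U(\prod_{I_Z}\partial_{ij})\F$.

The events $E_{U'}$ are disjoint. If $\kappa$ is large, their union contains the event $E$ that $S\in\cQ_Z$ with free entries in $U$. Conversely, on $E_{U'}$ the inequalities \eqref{e:lower} for $S$ give $\|S-b\|\le Ch$, by the same induction. So the union is contained in the event that the free entries of $S$ lie in $U$ and $|\nabla S_{ij}|\le Ch$ for all $(i,j)\in Z$. These events decrease to $E$ as $h\to0$. Therefore $\PP(E)=\int_U(\prod_{I_Z}\partial_{ij})\F$.
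\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Take $p=q=1$ and $(x_1,x_0,y_0,y_1)=(x,x',y,y')$. Let $a^c\in\cQ$ have entries
\[
a_{00}=c,\qquad a_{10}=\alpha,\qquad a_{01}=\beta,\qquad a_{11}=\alpha+\beta-c.
\]

\medskip\noindent\textbf{Step 1.} We show that
\begin{equation}\label{e:int}
\PP(S_{10}\le\alpha,\ S_{01}\le\beta)=\int_\R\tfrac12(\partial_{00}+\partial_{11})\F(a^c)\,dc .
\end{equation}
Lowering $a_{00}$ by $h$ keeps the array in $\cQ$. The resulting decrease of $\F$ is
\[
\PP\big(S_{10}\le\alpha,\ S_{01}\le\beta,\ c-h<S_{00}\le c,\ S_{11}\le\alpha+\beta-c\big).
\]
Dropping the last condition gives an upper bound. By the quadrangle inequality, dropping it and also replacing $\alpha$ by $\alpha-h$ gives a lower bound. Sum over $c$ in a mesh of size $h$ in $(-R,R]$, and let $h\to0$ and then $R\to\infty$. This shows that the left side of \eqref{e:int} equals $\int\partial_{00}\F(a^c)\,dc$. The same argument applies to $\partial_{11}$.

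\medskip\noindent\textbf{Step 2.} Write $\bs=\bz^{10}$, $\bt=\bz^{01}$, $\bz=\bz^{11}$, and
\[
\varrho(z)=\prod_k\frac{z-v_k}{(z-s_k)(z-t_k)},\qquad
M(w)=\prod_k\frac{(w-s_k)(w-t_k)}{(w-u_k)(w-v_k)}.
\]
At $a^c$ we have $\nabla\phi_{11}=0$. The interior integral in \eqref{e:chi} is then $I_0$, and applying $\partial_{11}$ replaces it by $I_1$, where
\[
I_m=\oint\frac{\prod_k\varrho(z_k)}{\Lambda(\bu,\bz)}\Big(\sum_k(u_k-z_k)\Big)^md\mu(\bz).
\]
In each variable the integrand is $O(|z|^{m-2})$ at infinity. Push the contours outward through $\bu$, taking the $u_k$ distinct. For $m=0$ all variables are caught at $\bu$. For $m=1$ that term vanishes, and the surviving terms have exactly one variable at infinity. We obtain
\[
I_0=\prod_k\varrho(u_k),\qquad
I_1=\sum_k\prod_{l\ne k}\frac{\varrho(u_l)}{u_k-u_l}=I_0\sum_k\Res_{w=u_k}M(w).
\]

The operator $\partial_{00}-\partial_{11}$ multiplies the integrand by $\sum_k(s_k+t_k-u_k-v_k)$. This is minus the sum of all residues of $M$. Since $\bu$ lies to the left of the imaginary axis and $\bv$ to the right, $\frac12(\partial_{00}+\partial_{11})$ multiplies $I_0$ by
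\[
\frac12\sum_k\Big(\Res_{w=u_k}M-\Res_{w=v_k}M\Big)=\lim_{R\to\infty}\int_{-\ii R}^{\ii R}\big(M(w)-1\big)\frac{dw}{2\pi\ii}.
\]

\medskip\noindent\textbf{Step 3.} Replace $I_0$ by $I_0M(w)$ in \eqref{e:chi}. The integrals over $\bs$ and $\bt$ now factor. By \eqref{e:chain} and the Cauchy--Binet formula, $\mathsf C(\bu,\bv)^2\chi_n$ becomes
\begin{equation}\label{e:dets}
e^{\phi_{00}[\bv]-\phi_{11}[\bu]}\,
\det\Big[\frac{H_{x'-x,\alpha-c}(u_k,v_l)}{w-u_k}\Big]
\det\Big[\frac{H_{y'-y,\beta-c}(u_k,v_l)}{w-v_l}\Big].
\end{equation}
Here we moved each axis contour to $\ii\R$, which produces the two residues in the definition of $H$. Using the Cauchy--Binet formula once more, in $\bu$, turns \eqref{e:F} into the Fredholm series of $D(c,w)$. The limit $w\to\ii\infty$ corresponds to replacing $M$ by $1$.

It remains to exchange the $w$-integral with the sum and the other integrals. The entries of the two determinants in \eqref{e:dets} have the forms
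\[
h_1+\frac{h_2}{w-u_k}\qquad\text{and}\qquad h_3+\frac{h_4}{w-v_l}.
\]
The $h_i$ do not depend on $w$ and are bounded by $Ce^{C(|u_k|^2+|v_l|^2)}$. So \eqref{e:dets} is a sum of $4^n$ monomials in the $(w-u_k)^{-1}$ and $(w-v_l)^{-1}$. By Hadamard's inequality their coefficients are at most $C^nn^ne^{C(|\bu|^2+|\bv|^2)}$.

The integral of a nonconstant monomial over $[-\ii R,\ii R]$ is at most $C^n\prod_k(1+|u_k|)(1+|v_k|)$, uniformly in $R$. The cubic exponentials and the factor $(n!)^{-2}$ make these bounds integrable and summable. By dominated convergence,
\[
\tfrac12(\partial_{00}+\partial_{11})\F(a^c)=\lim_{R\to\infty}\int_{-\ii R}^{\ii R}\big(D(c,w)-D(c,\infty)\big)\frac{dw}{2\pi\ii}.
\]
Together with \eqref{e:int}, this proves the theorem.
\end{proof}

\end{document}
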